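\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\bf Remark}
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator*{\Res}{Res}
\newcommand{\eps}{\varepsilon}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\sP}{\mathscr{P}}
\newcommand{\sK}{\mathscr{K}}
\newcommand{\ba}{\boldsymbol{\alpha}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\ul}{\underline}
\newcommand{\ol}{\overline}

\begin{document}
\title[Cubic Gauss sums: error terms and number fields]{Bias in cubic Gauss sums:\\ error terms and number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

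\begin{abstract}
Let $K$ be any number field containing the cube roots of unity. We prove, unconditionally, the smoothed form of Patterson's conjecture for cubic Gauss sums at the primes of $K$. The main term is a multiple of $X^{5/6}$ and the error term is $O(X^{7/9+\eps})$. For Kummer's original sums we also treat the sharp cut-off. There the error term is $O(X^{13/16+\eps})$ unconditionally, and $O(X^{3/4+\eps})$ under the Generalized Riemann Hypothesis.

The main ingredient is an amplified Type-I estimate for sextic Gauss sums. It comes from a large sieve for metaplectic Poincar\'e series, averaged over the level, whose frequencies are sixth powers.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Exponential sums over primes}
For a prime $p\equiv 1\pmod 3$ let
$$S_p=\sum_{x \bmod p}\exp(2\pi i x^3/p).$$
Kummer noticed in 1846 that these real numbers tend to be positive. Heath-Brown and Patterson \cite{HBP} showed that the effect disappears in the limit. Patterson \cite{Pat78} predicted that it survives at a lower order:\footnote{Each $p$ accounts for two primes of $\mathbb Z[\omega]$. As pointed out in \cite{OAI1}, the constant printed in \cite[Theorem 1.1]{DR} therefore belongs to $S_p/\sqrt p$ and not to $S_p/(2\sqrt p)$.}
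\begin{equation}\label{eq:pat}
\sum_{\substack{p\le X\\ p\equiv 1 \,(3)}}\frac{S_p}{\sqrt p}\sim \frac65\, c_*\frac{X^{5/6}}{\log X},\qquad c_*=\frac{(2\pi)^{2/3}}{3\Gamma(\frac23)}.
\end{equation}
Heath-Brown \cite{HB} bounded the left side by $O(X^{5/6+\eps})$. Dunn and Radziwi\l\l{} \cite{DR} proved a smoothed form of \eqref{eq:pat} under the Generalized Riemann Hypothesis (GRH), and a recent preprint of OpenAI \cite{OAI1} proves \eqref{eq:pat} unconditionally. Both papers work over $\Q(\omega)$, where $\omega=\exp(2\pi i/3)$. Both have the error term $o(X^{5/6}/\log X)$, since they save only logarithms on products of three primes of nearly equal norm.

Our first two theorems give explicit powers of $X$.

\begin{theorem}\label{thm:smooth}
Let $W$ be smooth and compactly supported in $(0,\infty)$, and let $\eps>0$. Then
$$\sum_{p\equiv 1\,(3)}\frac{S_p}{\sqrt p}\,W\Big(\frac pX\Big)=c_*\int_2^\infty W\Big(\frac uX\Big)\frac{du}{u^{1/6}\log u}+O(X^{7/9+\eps}).$$
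\end{theorem}

\begin{theorem}\label{thm:sharp}
For every $\eps>0$,
$$\sum_{\substack{p\le X\\ p\equiv 1\,(3)}}\frac{S_p}{\sqrt p}=c_*\int_2^X\frac{du}{u^{1/6}\log u}+O(X^{13/16+\eps}).$$
Under GRH for the Hecke characters of finite order of $\Q(\omega)$, the error term is $O(X^{3/4+\eps})$.
\end{theorem}

\subsection{Gauss sums over number fields}\label{sec:setup}
Theorem \ref{thm:smooth} holds with the same exponent over every number field $K$ containing the cube roots of unity. Let $S$ be a finite set of places of $K$ containing the infinite places, the places above $6$, and those ramified over $\Q$. Take $S$ so large that the ring $R$ of $S$-integers is principal. Put $k=\prod_{v\in S}K_v$ and $|x|=\prod_{v\in S}|x|_v$, so that $|c|=\#(R/cR)$ for $0\neq c\in R$.

Let $e$ be the restriction to $k$ of the standard character of $\mathbb A_K/K$, given by $\exp(2\pi i(z+\bar z))$ at each infinite place. Fix an embedding of $\mu_6(K)$ in $\mathbb C^\times$. For $n\mid 6$ define
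$$G_n(m,c)=\sum_{\substack{a\bmod c\\ (a,c)=1}}\Big(\frac ac\Big)_n e\Big(\frac{ma}{c}\Big),\qquad g(m,c)=\frac{G_3(m,c)}{|c|^{1/2}},\qquad g(c)=g(1,c).$$

Multiplying $c$ by a unit $\epsilon$ multiplies $g(m,c)$ by $(\epsilon/c)_3$. We therefore let $\mathcal M$ be the space of functions $\Psi$ on the finite group $k^\times/k^{\times3}$ such that $\Psi(\epsilon c)=\ol{(\epsilon/c)_3}\,\Psi(c)$ for $\epsilon\in R^\times$ and $0\ne c\in R$. Then $\Psi(c)g(m,c)$ depends only on $m$ and the ideal $cR$. We also allow a unitary Hecke character $\chi$ unramified outside $S$. We view it as a character of $k^\times/R^\times$, and normalise it to be trivial on the positive reals, embedded diagonally at the infinite places.

\begin{theorem}\label{thm:field}
Let $\Psi\in\mathcal M$ and $\chi$ be as above, and let $W$ be smooth and compactly supported in $(0,\infty)$. With $p$ running over the prime ideals of $R$, we have
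$$\sum_p\Psi(p)\chi(p)g(p)\log|p|\;W\Big(\frac{|p|}X\Big)=C(\Psi,\chi)\int_0^\infty W(x)x^{-1/6}dx\cdot X^{5/6}+O(X^{7/9+\eps}),$$
where
$$C(\Psi,\chi)=\frac{\zeta_S(2)}{\Res_{s=1}\zeta_S(s)}\cdot\Res_{s=5/6}\sum_c\frac{\Psi(c)\chi(c)g(c)}{|c|^s}.$$
This constant vanishes unless $\chi^3=1$. For $W$ with given support, the implied constant is $O(\|W\|_{C^N})$ for some $N=N(K,\eps)$.
\end{theorem}

Here $\zeta_S$, and later $L_S$, omit the Euler factors in $S$. The constant $C(\Psi,1)$ is a multiple of a Fourier coefficient of the cubic theta function of $K$. The twist covers sums over ray classes. Over $\Q(\omega)$ it also gives the bound $O(X^{7/9+\eps})$ for the smoothed sum of $g(\varpi)^j$ over primes $\varpi\equiv1\pmod 3$, for fixed $j$ with $3\nmid j$ and $|j|>1$.

We do not reach the square root error term conjectured by Heath-Brown \cite[p.~99]{HB}, and we prove nothing about the powers with $3\mid j$.

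\subsection{Cubic Gauss sums and the M\"obius function}
By the Hasse--Davenport relation, $\mu(c)g(c)$ is a conjugate sextic Gauss sum, up to a harmless factor. This classical identity was used to absorb the M\"obius function in OpenAI's proofs of the quasi-Riemann hypothesis \cite{OAI2,OAI3}. Those proofs also exploit the invariance of sextic symbols under sixth powers. We borrow both ideas. Our main estimate is, roughly,
\begin{equation}\label{eq:key}
\sum_{|q|\le Q}\Big|\sum_{q\mid c}\mu(c)g(c)W\Big(\frac{|c|}X\Big)\Big|\ll (QX)^\eps\big(X^{1/2}Q^{5/6}+X^{2/3}Q^{1/3}\big).
\end{equation}

The inner sum is the inner product of a Poincar\'e series and an incomplete Eisenstein series of level $q$, on the sixfold cover of $\mathrm{SL}_2$. Cauchy--Schwarz gives about $X^{1/2}$ for each large $q$ (compare \cite{Pat87}), which only recovers Heath-Brown's exponent $5/6$. To do better we amplify, in the sense of \cite{DFI}, using $G_6(\ell^6,c)=G_6(1,c)$ for $(\ell,c)=1$.

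The norm of the amplified Poincar\'e series is a sum of Kloosterman sums. We estimate it by switching to the complementary level, a device of Deshouillers and Iwaniec \cite{DI}, and by induction on the number of prime factors of $\ell$. This permits $|\ell|$ up to $Q^{1/3-\eps}$. Kloosterman sums are handled through inner products alone, in the spirit of \cite{GM}.

\subsection{The overall strategy of the proof}
We write $\Lambda=\mu*\log$ and meet the sums of $\mu(a)g(ab)$ over $|a|\asymp A$ and $|b|\asymp B$, where $AB=X$. If $B\le X^{1/3}$, then \eqref{eq:key} gives $X^{7/9+\eps}$. If $B>X^{1/3}$, then Kubota's functional equation replaces $B$ by $A/B<X^{1/3}$, and \eqref{eq:key} applies again. No Type-III sum appears. Even the optimal bound $X^{1/2}Q^{1/2}$ in \eqref{eq:key} would lead only to the exponent $2/3$ by this route.

Sections \ref{sec:poincare}--\ref{sec:typeI} establish \eqref{eq:key}, and Section \ref{sec:main} deduces Theorems \ref{thm:smooth} and \ref{thm:field}. Section \ref{sec:sharp} removes the smoothing. The conditional result has a separate short proof. It expands $\ol{g(p)}$ in about $|p|^{1/2}$ cubic characters, by the kind of formula used in \cite{EP} to compute theta coefficients.

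\section{Notational conventions}

Implied constants may depend on $K,S,\Psi,\chi,\eps$ and on the fixed compact sets denoted $\Omega,\Omega',\dots$. The value of $\eps$ may change from line to line. Sums over $a,b,c,d,p,q$ run over non-zero ideals of $R$, represented by generators, and $p$ is prime. A sum marked $c\in R$ or $c\in qR$ runs instead over non-zero elements. The measure on $k$ gives $k/R$ volume one, and $d^\times y=dy/|y|$.

For $X>0$ let $\ul X\in k^{\times 6}$ have components $X^{1/[K:\Q]}$ at the infinite places and $1$ elsewhere, so that $|\ul X|=X$. By the unit theorem, every ideal has a generator $c$ with $c/\ul{|c|}$ in a fixed compact subset of $k^\times$. We call such a generator \emph{balanced}. If $\Omega'\subset k$ is compact and $x\in k^\times$, then $x\Omega'$ contains $O(1+|x|)$ elements of $R$, and $O(\log^{\#S}(2+|x|))$ generators of any given ideal.

A \emph{weight} is a smooth function on $k^\times$ with the following properties. It is supported in a fixed compact set, it is invariant under a fixed open subgroup at the finite places, and its derivatives of order at most $N_0$ are $O(1)$. The constant $N_0$ is taken large enough for the statement at hand.

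\begin{remark}\label{rem:sup}
Let $L_i$ be finite linear combinations of point evaluations. A bound for $\sum_i|L_i(F)|$ valid for all weights $F$ implies the same bound for $\sum_i\sup_F|L_i(F)|$, after increasing $N_0$. Indeed $F(x)=\int\widehat F(\xi)F_0(x)e(\xi x)\,d\xi$ with a fixed cut-off $F_0$. The function $\sup_F|\widehat F|$ has compact support at the finite places and decays to order $N_0$ at the infinite ones.
\end{remark}

\section{Basic facts about Gauss sums}

For $n>1$ the sum $G_n(1,c)$ has modulus $\mu^2(c)|c|^{1/2}$. For coprime $a,b$, cubic reciprocity reads $(b/a)_3=\rho(a,b)(a/b)_3$. Here $\rho$ is the Hilbert symbol, a bicharacter of $k^\times/k^{\times3}$ with $\rho(a,a)=1$.

\begin{lemma}\label{le:mobius}
There is a function $\vartheta$ on $k^\times$, the product of a unitary character and a unimodular function on $k^\times/k^{\times6}$, such that
$$\mu(c)g(c)=\vartheta(c)|c|^{-1/2}\,\ol{G_6(1,c)}\qquad(0\ne c\in R).$$
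\end{lemma}
\begin{proof}
We may assume that $c$ is squarefree. Put $\tau_j=|c|^{-1/2}\sum_a(a/c)_6^j\,e(a/c)$. This is a product of normalised Gauss sums over the fields $R/p$ with $p\mid c$, and the additive characters do not depend on $j$. The Hasse--Davenport product formula gives $\tau_1\tau_4=\ol{(4/c)_6}\,\tau_2\tau_3$, and $\tau_4=\ol{\tau_2}$.

Next, $\tau_2^3=\mu(c)\vartheta_0(c)$, where $-|p|^{1/2}\vartheta_0(p)$ is the cubic Jacobi sum of $R/p$. By \cite{W52}, $\vartheta_0$ is a Hecke character unramified outside $3$. Hence
$$\mu(c)\tau_2=\vartheta_0(c)\ol{(4/c)_6}\,\tau_3\,\ol{\tau_1}.$$
By reciprocity, $(4/c)_6$ depends only on $c$ modulo $k^{\times6}$. The same holds for $\tau_3=|c|^{-1/2}\sum_{a\bmod c}e(a^2/c)$, by the product formula for the Weil index \cite{W64}.
\end{proof}

For $n\in\{3,6\}$ define the Kloosterman sum
$$S_n(m,m';c)=\sum_{ad\equiv1\,(c)}\Big(\frac ac\Big)_n e\Big(\frac{ma+m'd}{c}\Big),\qquad\text{so that}\quad S_n(m,0;c)=G_n(m,c).$$

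\begin{lemma}\label{le:powers}
Let $p\mid c$. Then $S_n(p^nm,p^nm';c)=0$ unless $c=p^nc_1$ with $c_1\in R$, in which case
\begin{equation}\label{eq:klo}
\frac{S_n(p^nm,p^nm';c)}{|c|}=\Big(1-\frac1{|p|}+\frac{\mathbf 1_{p\mid c_1}}{|p|}\Big)\frac{S_n(m,m';c_1)}{|c_1|}.
\end{equation}
For squarefree $\ell,q$ and finitely supported $\Phi$, it follows that
\begin{equation}\label{eq:hecke}
\sum_{c\in qR}\frac{G_n(\ell^n,c)}{|c|}\Phi(c)=\sum_{r,d\mid\ell}\lambda(r,d)\sum_{c\in[q/(q,r),\,d]R}\frac{G_n(1,c)}{|c|}\Phi(r^nc),
\end{equation}
where
$$\lambda(r,d)=\prod_{p\mid r,\ p\mid d}\frac1{|p|}\prod_{p\mid r,\ p\nmid d}\Big(1-\frac1{|p|}\Big)\prod_{p\nmid r,\ p\mid d}(-1).$$
\end{lemma}
\begin{proof}
If $p^i\,\|\,c$ with $0<i<n$, the exponential does not depend on $a$ modulo $p^i$, while $(\cdot/p)_n^i$ is non-trivial. So the sum vanishes. If $c=p^nc_1$, the summand depends only on $a$ modulo $c_1$, and counting lifts gives \eqref{eq:klo}.

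For \eqref{eq:hecke}, put $r=(c,\ell)$ and apply \eqref{eq:klo} at each $p\mid r$. Then $c=r^nc_1$ with $(c_1,\ell/r)=1$, so $G_n((\ell/r)^n,c_1)=G_n(1,c_1)$. Remove the coprimality condition by M\"obius inversion.
\end{proof}

\begin{lemma}\label{le:gab}
Let $a$ be squarefree. Then $g(a,b)=0$ unless $a=da_0$ and $b=d^2b_0$ with $da_0b_0$ squarefree. In that case
$$\rho(a,b)g(a)g(a,b)=|d|^{1/2}g(a_0b_0).$$
\end{lemma}
\begin{proof}
For coprime $b_1,b_2$ we have $g(a,b_1b_2)=(b_1/b_2)_3(b_2/b_1)_3\,g(a,b_1)g(a,b_2)$. For $i\ge1$, the sum $g(a,p^i)$ vanishes unless $p^{i-1}\,\|\,a$. This gives the support. Also $g(da_0,d^2)=|d|^{1/2}(a_0/d)_3\,\ol{g(d)}$. Hence
\begin{align*}
g(a,b)&=\rho(d,b_0)^2|d|^{1/2}(a_0/d)_3\,\ol{g(d)}\,g(a_0,b_0),\\
g(a)&=\rho(a_0,d)(a_0/d)_3^2\,g(d)g(a_0),\\
\rho(a,b)&=\rho(d,b_0)\rho(a_0,d)^2\rho(a_0,b_0).
\end{align*}
Multiply these and use $\rho(a_0,b_0)g(a_0)g(a_0,b_0)=g(a_0b_0)$.
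\end{proof}

For $0\ne a\in R$ and $\Re w>1$ put
$$\psi^*(a,w;\Psi)=L_S(3w-\tfrac12,\chi^3)\sum_b\frac{\Psi(b)\chi(b)g(a,b)}{|b|^w}.$$
This is a Fourier coefficient of Kubota's cubic Eisenstein series \cite{Kub}. We quote its basic properties from the theory of Kazhdan and Patterson \cite[Chapter II]{KP}; see also \cite{Pat87,EP}. For $\chi=1$, the only case needed in Theorems \ref{thm:smooth} and \ref{thm:sharp}, the functional equation is \cite[Theorem 1]{BB}.

\begin{prop}\label{prop:fe}
\textup{(i)} The function $\psi^*(a,w;\Psi)$ is meromorphic on $\mathbb C$, with polynomial growth in vertical strips. It is holomorphic, apart from possible simple poles at $\frac16$ and $\frac56$ when $\chi^3=1$.

\textup{(ii)} For $\Re w<0$,
$$\psi^*(a,w;\Psi)=\chi(a)|a|^{1/2-w}L_S(\tfrac52-3w,\ol\chi^3)\sum_b\gamma(w;a,b)\frac{\ol\chi(b)g(a,b)}{|b|^{1-w}}.$$
Here $\gamma(w;a,b)$ depends on $a,b$ only modulo $k^{\times3}$, and is holomorphic with polynomial growth in the strips of $\Re w<0$. If $\chi=1$, it is a finite linear combination of exponentials $\kappa^w$, with $\kappa>0$, multiplied by
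$$\Big(\frac{\Gamma(\frac56-w)\Gamma(\frac76-w)}{\Gamma(w-\frac16)\Gamma(w+\frac16)}\Big)^{[K:\Q]/2}\prod_{v\in S,\ v\nmid\infty}\big(1-N(v)^{3w-5/2}\big)^{-1}.$$

\textup{(iii) (Periodicity theorem.)} If $\chi=1$, the residue at $\frac56$ is unchanged when $a$ is multiplied by the cube of a non-zero element of $R$.
\end{prop}

\section{Poincar\'e series}\label{sec:poincare}

Let $n\in\{3,6\}$ and $G=\mathrm{SL}_2(k)$, and write
$$\bn(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad \bt(y)=\begin{pmatrix}y&0\\0&y^{-1}\end{pmatrix},\qquad \bar\bn(u)=\begin{pmatrix}1&0\\u&1\end{pmatrix}.$$
In the coordinates $\bn(x)\bt(y)\bar\bn(u)$, Haar measure is $|y|^{-2}dx\,d^\times y\,du$. Let $\widetilde G=G\times\mu_n$ be the extension defined by Kubota's cocycle
$$\sigma(g,g')=\prod_{v\in S}\Big(\frac{\mathsf x(g_vg'_v)}{\mathsf x(g_v)},\frac{\mathsf x(g_vg'_v)}{\mathsf x(g'_v)}\Big)_v .$$
Here $(\cdot,\cdot)_v$ is the Hilbert symbol of order $n$, and $\mathsf x$ is the first non-zero entry of the bottom row. The cocycle equals $1$ if either argument is $\bn(x)\bt(y)$ with $y\in k^{\times n}$. By the Steinberg relations, it also equals $1$ on pairs $(\bar\bn(u),\bar\bn(u'))$.

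Normalise the Hilbert symbol suitably. Kubota's theorem \cite{Kub,BB} then says that
$$\gamma=\begin{pmatrix}a&b\\c&d\end{pmatrix}\longmapsto\gamma^*=\big(\gamma,(a/c)_n\big)$$
is a homomorphism $\mathrm{SL}_2(R)\to\widetilde G$, where the symbol means $1$ if $c=0$. Let $\Gamma_0(q)$ be the subgroup defined by $q\mid c$.

Given a finitely supported sequence $\ba=(\alpha_m)_{m\in R}$, in which $m=0$ is allowed, define
\begin{equation}\label{eq:f}
f\big(\bn(x)\bt(y)\bar\bn(u),\zeta\big)=\zeta\,|y|\phi(y)\eta(u)\sum_m\alpha_me(mx),
\end{equation}
and set $f=0$ off this cell. We say that $f$ has \emph{coefficients} $\ba$ and \emph{scale} $(y_0,\delta)\in k^{\times n}\times k^\times$ if $\phi$ and $\eta$ are measurable and
$$|\phi|\le\mathbf 1_{y_0\Omega},\qquad|\eta|\le|\delta|^{-1/2}\mathbf 1_{\delta\Omega'}.$$
Here $\Omega\subset k^{\times n}$ and $\Omega'\subset k$ are fixed compact sets. Such an $f$ has $L^2$-norm $O(\|\ba\|_2)$ on $\bn(R)\backslash G$. Put
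$$\sP_qf(g)=\sum_{\gamma\in\bn(R)\backslash\Gamma_0(q)}f(\gamma^*g).$$
Inner products of these series are taken over $\Gamma_0(q)\backslash G$. For a kernel $H$ let
\begin{multline*}
\sK_q(\ba,\ba';H)=\sum_{m,m'}\alpha_m\ol{\alpha'_{m'}}\sum_{c\in qR}\frac{S_n(m,m';c)}{|c|}\\
\times\iint H(y,y',cyy')\,e\Big(-\frac{my}{cy'}-\frac{m'y'}{cy}\Big)d^\times y\,d^\times y'.
\end{multline*}
For $f,f'$ of the form \eqref{eq:f}, we write $\sK_q(f,f')$ for this expression with
$$H(y,y',u)=\phi(y)\ol{\phi'(y')}h(u),\qquad h(u)=\int\eta(u+v)\ol{\eta'(v)}\,dv.$$

\begin{lemma}\label{le:inner}
Let $f,f'$ have coefficients $\ba,\ba'$ and arbitrary scales.

\textup{(i)} We have $\langle\sP_qf,\sP_qf'\rangle=\sK_q(f,f')+O(\|\ba\|_2\|\ba'\|_2)$. The error term is absent if $\alpha_0=0$ and $\ba'$ is supported at $0$.

\textup{(ii)} For every prime $p$, we have $\|\sP_qf\|^2\le(|p|+1)\|\sP_{pq}f\|^2$.

\textup{(iii)} If $f$ has scale $(1,\delta)$, then $\|\sP_qf\|^2\ll(1+|\delta|)\|\ba\|_2^2$.
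\end{lemma}
\begin{proof}
(i) Unfold $\sP_qf'$. The terms of $\sP_qf$ with $c=0$ come from $\gamma=\bt(\epsilon)$ with $\epsilon\in R^\times$. Only $O(1)$ of them meet the support of $f'$, and they give the error term. In the special case the integral over $x$ annihilates them.

For $c\ne0$, group the terms into double cosets, indexed by $c$ and $d$ modulo $c$. This unfolds the integral to $G$. We have
$$\gamma\,\bn\Big(\frac{y'}{cy}-\frac dc\Big)\bt(y')\bar\bn(v)=\bn\Big(\frac ac-\frac y{cy'}\Big)\bt(y)\bar\bn(cyy'+v).$$
No cocycle arises in this identity when $y,y'\in k^{\times n}$. Now substitute $x=y'/(cy)-d/c$, for which $dx=|y'/(cy)|\,d^\times y$.

(ii) The series $\sP_qf$ is a sum of $[\Gamma_0(q):\Gamma_0(pq)]\le|p|+1$ left translates of $\sP_{pq}f$. Apply Cauchy--Schwarz and integrate.

(iii) By Cauchy--Schwarz it suffices to show that $\sP_qf(g)$ has $O(1+|\delta|)$ non-zero terms. Suppose that $\gamma g$ and $\gamma'g$ lie in the support of $f$, with coordinates $(y,u)$ and $(y',u')$. The lower left entry of $\gamma\gamma'^{-1}$ is $(u-u')/(yy')$. So either $|u-u'|\gg1$, or $u=u'$ and $y/y'$ is one of $O(1)$ units. Finally, $\delta\Omega'$ can be covered by $O(1+|\delta|)$ sets on which $|u-u'|$ is smaller than a given constant.
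\end{proof}

If $\Theta$ is the Fourier transform of a measure on $k^3$, let $\|\Theta\|$ be the total variation of that measure. This norm is submultiplicative and invariant under dilation of each variable. For smooth functions of compact support it is controlled by finitely many derivatives. By Plancherel's theorem, $\|h\|\ll1$.

\begin{lemma}\label{le:sep}
Let $H(y,y',u)=\phi(y)\ol{\phi'(y')}\Theta(y,y',u)$. Assume that $|\phi|\le\mathbf 1_{y_0\Omega}$ and $|\phi'|\le\mathbf 1_{y_0'\Omega}$, and that $\Theta$ vanishes unless $u\in\delta\Omega'$. Then
$$\sK_q(\ba,\ba';H)=\int\sK_q(f_\xi,f'_\xi)\,d\nu(\xi),$$
where $\nu$ has total variation $O(\|\Theta\|)$. The functions $f_\xi,f_\xi'$ have coefficients $\ba,\ba'$ and scales $(y_0,\delta)$, $(y_0',\delta)$. None of $\nu,f_\xi,f'_\xi$ depends on $q$.
\end{lemma}
\begin{proof}
Fix a smooth $\eta_0:k\to[0,1]$ of compact support such that $h_0(u)=\int\eta_0(u+v)\eta_0(v)dv$ is positive near $\Omega'$. Write
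$$\frac{\Theta(y,y',u)}{h_0(u/\delta)}=\int e(\xi_1y+\xi_2y'+\xi_3u)\,d\nu(\xi).$$
In \eqref{eq:f} use $\phi(y)e(\xi_1y)$ for $f_\xi$ and $\phi'(y)e(-\xi_2y)$ for $f_\xi'$. For both, take $\eta(u)=|\delta|^{-1/2}\eta_0(u/\delta)e(\xi_3u)$.
\end{proof}

\section{A large sieve in the level aspect}

In this section $n=6$. For $P\ge2$ and $i\geq1$, let $\mathcal P_i$ contain one balanced generator of each prime with $2^iP<|p|\le2^{i+1}P$. An \emph{amplifier of length $j$} is a sequence of the form
$$\alpha_m=\begin{cases}\beta(p_1)\cdots\beta(p_j)&\text{if }m=(p_1\cdots p_j)^6\text{ with }p_i\in\mathcal P_i,\\0&\text{otherwise,}\end{cases}$$
where $|\beta|\le1$. It satisfies $\|\ba\|_2^2\ll_jP^j$.

\begin{prop}\label{prop:sieve}
Fix $j\ge0$. Suppose that the coefficients of $f$ form an amplifier of length $j$, and that $f$ has scale $(1,\delta)$ with $|\delta|\ll P^{6j}$. Then for all $Q>0$,
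$$\sum_{|q|\le Q}\|\sP_qf\|^2\ll P^{j+\eps}\big(Q+P^{3/2}|\delta|^{1/2}\big).$$
\end{prop}
\begin{proof}
We use induction on $j$, for all choices of the compact sets at once. The case $j=0$ is Lemma \ref{le:inner}(iii). Let $j\ge1$.

\subsubsection*{Removing one prime}
Write $f=\sum_{p\in\mathcal P_j}\beta(p)f_p$, where $f_p$ contains the frequencies divisible by $p^6$. Obtain $f_p^\flat$ from $f_p$ by dividing the frequencies by $p^6$ and replacing $\eta(u)$ by $|p|^3\eta(p^6u)$. Its coefficients form an amplifier of length $j-1$, its scale is $(1,\delta/p^6)$, and its function $h$ is $h(p^6u)$. Put $q^*=q/(q,p^5)$. By \eqref{eq:klo},
$$\sK_{pq}(f_p,f_p)=\Big(1-\frac1{|p|}\Big)\sK_{q^*}(f_p^\flat,f_p^\flat)+\frac1{|p|}\sK_{[q^*,p]}(f_p^\flat,f_p^\flat).$$
Parts (i) and (ii) of Lemma \ref{le:inner} now give
$$\|\sP_qf_p\|^2\ll P\big(\|\sP_{q^*}f_p^\flat\|^2+\|\sP_{[q^*,p]}f_p^\flat\|^2+P^{j-1}\big).$$
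For fixed $p$, each new level arises from $O(1)$ values of $q$ and has norm at most $|pq|$. Cauchy--Schwarz in $p$ and the induction hypothesis yield
\begin{equation}\label{eq:weak}
\sum_{|q|\le Q}\|\sP_qf\|^2\ll P^3P^{j-1+\eps}\big(PQ+P^{-3/2}|\delta|^{1/2}\big)=P^{j+\eps}\big(P^3Q+P^{1/2}|\delta|^{1/2}\big).
\end{equation}
This holds for every $f$ as in the statement. It remains to remove the factor $P^3$.

\subsubsection*{Large levels}
Put $Q_1=P^{3/2}|\delta|^{1/2}$ and suppose that $Q\ge\max(1,Q_1)$. Let $V\ge\mathbf 1_{[1,2]}$ be smooth and compactly supported in $(0,\infty)$. Then
$$\sum_{Q\le|q|<2Q}\|\sP_qf\|^2\le\sum_qV\Big(\frac{|q|}Q\Big)\sK_q(f,f)+O(P^jQ).$$
In $\sK_q$ we pass to the complementary divisor $q'=c/q$. With $u=cyy'$,
$$\sum_{q\mid c}V\Big(\frac{|q|}Q\Big)=\sum_{q'\mid c}V\Big(\frac{|u|}{|yy'q'|Q}\Big).$$
Only $|q'|\le Q'$ contribute, where $Q'\ll|\delta|/Q$.

Take a smooth partition of unity $\sum_{\delta'}\theta(u/\delta')=1$ on $k^\times$. Here $\theta$ has compact support and $\delta'$ runs over a discrete cocompact subgroup. The variable $u/\delta$ is confined to a compact subset of $k$, and $|u|\gg|c|\ge1$. So only $O(\log^{\#S}P)$ values of $\delta'$ occur, and they satisfy $|\delta'|\ll|\delta|$.

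Now write $V(x)=\int\widehat V(\tau)x^{i\tau}d\tau$. The powers of $|y|$ and $|y'|$ are absorbed in the two copies of $\phi$. Apply Lemma \ref{le:sep} with $\Theta=h(u)\theta(u/\delta')|u|^{i\tau}$, whose norm is $O((1+|\tau|)^{O(1)})$. This produces functions $f_\xi,f_\xi'$ with the same coefficients as $f$ and with scale $(1,\delta')$. By Lemma \ref{le:inner}(i) and \eqref{eq:weak},
\begin{align*}
\sum_{|q'|\le Q'}|\sK_{q'}(f_\xi,f'_\xi)|&\ll\sum_{|q'|\le Q'}\big(\|\sP_{q'}f_\xi\|^2+\|\sP_{q'}f'_\xi\|^2+P^j\big)\\
&\ll P^{j+\eps}\Big(\frac{P^3|\delta|}Q+P^{1/2}|\delta|^{1/2}\Big).
\end{align*}
Since $Q\ge Q_1$, we conclude that
\begin{equation}\label{eq:large}
\sum_{Q\le|q|<2Q}\|\sP_qf\|^2\ll P^{j+\eps}Q.
\end{equation}

\subsubsection*{Small levels}
Let $1\le Q<Q_1$ and $Q\le|q|<2Q$. Average Lemma \ref{le:inner}(ii) over the primes with $C_0Q_1/Q<|p|\le2C_0Q_1/Q$, where $C_0$ is a large constant. Each level $pq$ occurs $O(\log P)$ times, and $Q_1\le|pq|\ll Q_1$. By the prime ideal theorem and \eqref{eq:large}, the sum of $\|\sP_qf\|^2$ over these $q$ is $O(P^{j+\eps}Q_1)$. Summing over dyadic ranges completes the induction.
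\end{proof}

\section{Type I estimates}\label{sec:typeI}

\begin{prop}\label{prop:typeI}
For $Q\ge1$ and $X>0$, with the supremum taken over weights,
$$\sum_{|q|\le Q}\sup_F\Big|\sum_{c\in qR}\mu(c)g(c)F(c/\ul X)\Big|\ll(QX)^\eps\big(X^{1/2}Q^{5/6}+X^{2/3}Q^{1/3}\big).$$
\end{prop}
\begin{proof}
Fix $\eps\in(0,\frac1{12})$ and a weight $F$. For $x\in k^{\times6}$ put
$$\Sigma_q(x;\ell)=\sum_{c\in qR}\frac{G_6(\ell^6,c)}{|c|}F\Big(\frac cx\Big),\qquad\mathscr D(Q,x)=\sum_{|q|\le Q}|\Sigma_q(x;1)|.$$
Only squarefree $q$ contribute to $\mathscr D$, and $\mathscr D$ vanishes unless $|x|\gg1$. By Lemma \ref{le:mobius} and Remark \ref{rem:sup}, it suffices to prove that
\begin{equation}\label{eq:goal}
\mathscr D(Q,x)\ll\mathscr B(Q,x):=(Q|x|)^\eps\big(Q^{5/6}+|x|^{1/6}Q^{1/3}\big).
\end{equation}

\subsubsection*{The amplified sum}
Take $J$ large in terms of $\eps$, suppose that $Q$ is large, and put $P=Q^{1/(3J+2)}$. Let $\mathcal L=\mathcal P_1\cdots\mathcal P_J$, so that $\#\mathcal L\gg(P/\log P)^J$. Put $\delta=\ul{P^{6J}}$ and $y_0=\delta/x$. Fix a smooth $\phi_0$ with compact support in $k^{\times6}$ and $\int\phi_0\,d^\times y=1$. For $m=\ell^6$ with $\ell\in\mathcal L$, let
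\begin{equation}\label{eq:H}
H_m(y,y',u)=\phi_0(y)\phi_0\Big(\frac{y'}{y_0}\Big)F\Big(\frac u{xyy'}\Big)e\Big(\frac{my^2}u\Big).
\end{equation}
With this kernel and $m'=0$, the double integral in $\sK_q$ equals $F(c/x)$.

In the variables $y$, $y'/y_0$, $u/\delta$ and $m/\delta$, the kernel depends only on $F$. Moreover $m/\delta$ stays in a compact subset of $k^\times$. Cut off smoothly in $m/\delta$ and expand in unitary characters of $k^\times$. Each character, restricted to the $\ell^6$, is an amplifier of length $J$. By Lemmas \ref{le:sep} and \ref{le:inner}(i),
$$\sum_{\ell\in\mathcal L}\Sigma_q(x;\ell)=\int\langle\sP_qf_\xi,\sP_qf'_\xi\rangle\,d\nu(\xi),$$
where $\nu$ has total variation $O(1)$. Here $f_\xi$ is as in Proposition \ref{prop:sieve}. The function $f'_\xi$ has scale $(y_0,\delta)$ and the single coefficient $\alpha_0'=1$.

Since $P^{3/2}|\delta|^{1/2}\le Q$, we have $\sum_{|q|\le Q}\|\sP_qf_\xi\|^2\ll P^{J+\eps}Q$. The sum $S_6(0,0;c)$ has modulus at most $|c|$, and vanishes unless $cR$ is a sixth power. The moduli in $\sK_q(f_\xi',f_\xi')$ lie in a set $\delta y_0^{-2}\Omega'$, and $|\delta y_0^{-2}|\le|x|^2$. So Lemma \ref{le:inner}(i) and the divisor bound give
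$$\sum_{|q|\le Q}\|\sP_qf'_\xi\|^2\ll Q+|x|^{1/3+\eps}.$$
By Cauchy--Schwarz, for $J$ large enough,
\begin{equation}\label{eq:amp}
\sum_{|q|\le Q}\Big|\frac1{\#\mathcal L}\sum_{\ell\in\mathcal L}\Sigma_q(x;\ell)\Big|\ll P^{-J/2+\eps}Q^{1/2}\big(Q+|x|^{1/3+\eps}\big)^{1/2}\ll\mathscr B(Q,x).
\end{equation}
The same argument with $\mathcal L=\{1\}$ and $\delta=1$ proves \eqref{eq:goal} for bounded $Q$.

\subsubsection*{Removing the amplifier}
Fix $X_0$, and let $M$ be the supremum of $\mathscr D(Q,x)/\mathscr B(Q,x)$ over $Q\ge1$ and $x\in k^{\times6}$ with $|x|\le X_0$. It is finite by the trivial bound. For squarefree $q$, \eqref{eq:hecke} reads
$$\Sigma_q(x;\ell)=\sum_{r,d\mid\ell}\lambda(r,d)\,\Sigma_{[q/(q,r),\,d]}(x/r^6;1).$$
The term $r=d=1$ is $\Sigma_q(x;1)$. In any other term, write $r=\prod_{i\in I}p_i$ and $d=\prod_{i\in I'}p_i$. Take absolute values, sum over $q$, and average over $\ell$.

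Fix the $p_i$ with $i\in I$. The level $[q/(q,r),d]$ has norm $O(QP^{\#I'})$, so it has $O_J(1)$ prime factors of norm exceeding $P$. Hence it arises from $O_J(1)$ choices of $q$ and $(p_i)_{i\in I'\setminus I}$. Each $i\in I'$ supplies a factor $O(P^{-1}\log P)$. This comes from $\lambda(r,d)$ if $i\in I$, and from the average otherwise. The contribution of the pair $(I,I')$ is therefore
\begin{align*}
&\ll_J\Big(\frac{\log P}P\Big)^{\#I'}\max_r\mathscr D\big(O(QP^{\#I'}),x/r^6\big)\\
&\ll_J\big(P^{-1/12}\log P\big)^{\#I'}P^{-6\eps\#I}M\mathscr B(Q,x).
\end{align*}
Once $Q$ exceeds a constant independent of $X_0$, these terms total at most $\frac12M\mathscr B(Q,x)$. Together with \eqref{eq:amp} and the case of bounded $Q$, this gives $M\le O(1)+\frac12M$. So $M\ll1$ uniformly in $X_0$, which proves \eqref{eq:goal}.
\end{proof}

\begin{corollary}\label{cor:bil}
For $A\gg1$ and $B\ge1$,
$$\sum_{|b|\le B}\sup_F\Big|\sum_{a\in R}\mu(a)g(a)g(a,b)F(a/\ul A)\Big|\ll(AB)^\eps A^{1/2}B\big(B^{1/3}+A^{1/6}\big).$$
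\end{corollary}
\begin{proof}
The summand does not depend on the generator $b$. By Lemma \ref{le:gab} we may take $b=d^2b_0$, with $d$ and $b_0$ balanced. Put $c=ab_0/d$. Then $b_0\mid c$, $(c,d)=1$ and
$$\mu(a)g(a)g(a,b)=\ol{\rho(a,b)}\,|d|^{1/2}\mu(db_0)\,\mu(c)g(c).$$
The factor $\rho$ is absorbed in the weight. Detect $(c,d)=1$ by a sum over $d'\mid d$. For fixed $d,d'$ and each dyadic range of $|b_0|$, apply Proposition \ref{prop:typeI} with $q=b_0d'$. Here $Q\ll B/|d|$ and $X\ll AB/|d|^3$. This gives the stated bound multiplied by $|d|^{-11/6+\eps}$, which is summable over $d$.
\end{proof}

\section{Proof of Theorems \ref{thm:smooth} and \ref{thm:field}}\label{sec:main}

If $\chi^3=1$ we absorb $\chi$ in $\Psi$. So we may assume that $\chi=1$ or $\chi^3\ne1$. Put
$$\bg(c)=\Psi(c)\chi(c)g(c),\qquad\mathcal D(s)=\sum_p\frac{\bg(p)\log|p|}{|p|^s},\qquad z_d=\chi(d)^3|d|^{1/2-3s}.$$

\subsection*{Initial reduction}
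The function $\Psi_a(b)=\Psi(ab)\rho(a,b)$ lies in $\mathcal M$ and depends only on $a$ modulo $k^{\times3}$. For squarefree $a$ and $\Re s>1$, Lemma \ref{le:gab} gives
\begin{equation}\label{eq:Ea}
E_a(s):=\frac{\chi(a)g(a)}{|a|^s}\sum_b\frac{\Psi_a(b)\chi(b)g(a,b)}{|b|^s}=\sum_{d\mid a}z_d\sum_{\substack{(a/d)\mid c\\(c,d)=1}}\frac{\bg(c)}{|c|^s}.
\end{equation}
Multiply by $-\mu(a)\log|a|$ and sum over $a=da_0$. Since
$$-\sum_{a_0\mid c}\mu(a_0)\log|da_0|=\Lambda(c)-\mathbf 1_{cR=R}\log|d|,$$
we obtain
\begin{equation}\label{eq:identity}
-\sum_a\frac{\mu(a)\chi(a)g(a)\log|a|}{|a|^s}\psi^*(a,s;\Psi_a)=\sum_p\frac{\bg(p)\log|p|}{|p|^s(1-z_p)}-\frac{L_S'}{L_S}(3s-\tfrac12,\chi^3).
\end{equation}
The right side differs from $\mathcal D(s)$ by a function that is holomorphic and bounded for $\Re s\ge\frac23$.

Let $\Pi(s)=(s-\frac16)(s-\frac56)$. Then $\Xi(a,s)=\Pi(s)\psi^*(a,s;\Psi_a)$ is entire. Take a smooth dyadic partition $\sum_AV(|a|/A)=1$. Choose a smooth $\Upsilon$ of compact support on $k^\times$ with $\sum_{\epsilon\in R^\times}\Upsilon(\epsilon x)=V(|x|)$. Then $\Pi(s)$ times the left side of \eqref{eq:identity} equals $-\sum_{A\gg1}Z_A(s)$, where
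$$Z_A(s)=\sum_{a\in R}\frac{\mu(a)\chi(a)g(a)\log|a|}{|a|^s}\,\Upsilon(a/\ul A)\,\Xi(a,s).$$

\subsection*{Analytic continuation}
Let $s=\sigma+it$ with $\frac23\le\sigma\le1+\frac\eps2$, and put $Y=A^{1/2}$. By Cauchy's theorem,
\begin{equation}\label{eq:afe}
\Xi(a,s)=\frac1{2\pi i}\Big(\int_{(2)}-\int_{(-1)}\Big)\Xi(a,w)Y^{w-s}\exp\big((w-s)^2\big)\frac{dw}{w-s}.
\end{equation}
Insert the defining series on the first line, and Proposition \ref{prop:fe}(ii) on the second. Split both series into dyadic ranges $|b|\asymp B$. When $B\le Y$, move the two lines to $\Re w=1+\eps$ and $\Re w=-\eps$.

The lines are now $\Re w=\upsilon$ and $\Re w=1-\upsilon$, where $\upsilon=1+\eps$ if $B\le Y$ and $\upsilon=2$ otherwise. On both lines, the powers of $|a|$, $|b|$ and $Y$ together have size $A^{-\sigma}Y^{\upsilon-\sigma}B^{-\upsilon}$. Apart from this factor, the sum over $a$ is of the type in Corollary \ref{cor:bil}. Its weight is multiplied by $O(A^\eps(1+|s|+|w|)^{O(1)})$. Each range therefore contributes
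$$\ll(1+|t|)^{O(1)}(AB)^{2\eps}A^{1/2-\sigma}Y^{1-\sigma}(B/Y)^{1-\upsilon}\big(B^{1/3}+Y^{1/3}\big).$$
Summing over $B$ gives
\begin{equation}\label{eq:ZA}
Z_A(s)\ll(1+|t|)^{O(1)}A^{\frac32(\frac79-\sigma)+O(\eps)}.
\end{equation}
Hence $\Pi(s)\mathcal D(s)$ is holomorphic for $\Re s>\frac79$, with polynomial growth in each smaller half-plane. Mellin inversion now gives Theorem \ref{thm:field}, with the constant $\Res_{s=5/6}\mathcal D(s)$.

\subsection*{The residue}
If $\chi^3\ne1$, then $\Xi(a,\frac56)=0$ for all $a$, so there is no pole. Let $\chi=1$. For squarefree $d$ let $r_d$ be the residue at $\frac56$ of
$$D_d(s)=\sum_{d\mid c}\bg(c)|c|^{-s}.$$
The identity \eqref{eq:hecke}, with $n=3$ and summed over ideals, gives
$$\frac{\psi^*(\ell^3,s;\Psi)}{\zeta_S(3s-\frac12)}=\sum_{r,d\mid\ell}\lambda(r,d)|r|^{3/2-3s}D_d(s).$$
This triangular system continues each $D_d$ to $\Re s>\frac12$. By Proposition \ref{prop:fe}(iii), for all squarefree $\ell$,
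$$r_1=\sum_{d\mid\ell}r_d\prod_{p\mid d}\big(|p|^{-2}-1\big)\prod_{p\mid\ell/d}\big(1+|p|^{-1}-|p|^{-2}\big).$$
The unique solution is $r_d=r_1\prod_{p\mid d}(|p|+1)^{-1}$. Thus \eqref{eq:Ea} gives
\begin{equation}\label{eq:res}
\Res_{s=5/6}E_a(s)=r_1\prod_{p\mid a}\Big(\frac1{|p|+1}+\frac1{|p|^2}\cdot\frac{|p|}{|p|+1}\Big)=\frac{r_1}{|a|}.
\end{equation}
By the prime ideal theorem with its classical error term,
$$\Res_{s=5/6}\mathcal D(s)=-r_1\zeta_S(2)\sum_A\sum_a\frac{\mu(a)\log|a|}{|a|}V\Big(\frac{|a|}A\Big)=\frac{r_1\zeta_S(2)}{\Res_{s=1}\zeta_S(s)}.$$
This proves Theorem \ref{thm:field}.

\subsection*{The Eisenstein field}
Let $K=\Q(\omega)$ and $S=\{\infty,\sqrt{-3},2\}$. Each non-zero ideal of $R$ has a unique generator $c\in\mathbb Z[\omega]$ that is odd and satisfies $c\equiv1\pmod3$. Call it \emph{primary}. By cubic reciprocity there is a $\Psi\in\mathcal M$ equal to $1$ on primary elements. For such $c$, the sum $g(c)$ is the sum $\tilde g(c)$ of \cite{DR}.

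We apply \cite[Proposition 5.2]{DR} with $r=1$ and $r=-2$. It shows that $\sum_{c\equiv1(3)}\tilde g(c)N(c)^{-s}$ has residue
$$\frac{(2\pi)^{5/3}}{3^{7/2}\Gamma(\frac23)\cdot\frac89\zeta_K(2)}$$
at $\frac56$, and that the even $c$ supply one fifth of it. We also have $\zeta_S(2)=\frac{15}{16}\cdot\frac89\zeta_K(2)$ and $\Res_{s=1}\zeta_S=\frac34\cdot\frac{2\pi}{9\sqrt3}$. So $C(\Psi,1)=c_*$.

If $p=\varpi\ol\varpi$, then $S_p/\sqrt p=g(\varpi)+g(\ol\varpi)$. The inert primes contribute $O(X^{1/2})$. Applying Theorem \ref{thm:field} to $W(x)/\log(Xx)$ gives Theorem \ref{thm:smooth}. \qed

\begin{remark}
When $r_1\ne0$, \eqref{eq:ZA} and \eqref{eq:res} show that smooth sums of $\mu(a)$ of length $A$ are $O(A^{11/12+\eps})$. So the argument recovers the exponent of \cite{OAI3}. Better zero-free half-planes are known \cite{OAI2,Liu}, and none is used here.
\end{remark}

\section{Proof of Theorem \ref{thm:sharp}}\label{sec:sharp}

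We keep $K=\Q(\omega)$ and $\chi=1$, with $\Psi$ as above, and represent ideals by primary generators. For $x\in k$ write $N(x)=x_\infty\ol{x_\infty}$. By partial summation, it suffices to estimate
$$\mathscr S(X)=\sum_{N(c)\le X}\Lambda(c)g(c)-\frac65c_*X^{5/6}.$$

\subsection{Type I estimates at large height}

\begin{lemma}\label{le:height}
Fix $C_0$. Let $T=|t|$ be large, and let $1\ll Q,X,A,B\le T^{C_0}$. Then
\begin{align}
\sum_{|q|\le Q}\sup_F\Big|\sum_{c\in qR}\mu(c)g(c)N(c)^{it}F(c/\ul X)\Big|&\ll T^\eps X^{1/2}(QT)^{5/6},\label{eq:h6}\\
\sum_{N(a)\asymp A}\sup_F\Big|\sum_{b\in R}g(a,b)N(b)^{it}F(b/\ul B)\Big|&\ll(AB)^{1/2}(A+T^2)^{1/2}.\label{eq:h3}
\end{align}
\end{lemma}
\begin{proof}
Call a quantity negligible if it is $O(T^{-C})$ with $C$ as large as we please. Let $n\in\{3,6\}$ and $x\in k^{\times n}$. Consider frequencies $m$ with $m/\ul M$ in a fixed compact subset of $k^\times$, where $1\ll M,|x|\le T^{O(1)}$. Put $\delta=\ul{M/T^2}$ and $y_0=\delta/x$. Replace \eqref{eq:H} by
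$$H_m(y,y',u)=N\Big(\frac y{y'}\Big)^{it}\phi_1(y)\phi_0\Big(\frac{y'}{y_0}\Big)F\Big(\frac u{xyy'}\Big)e_{\rm fin}\Big(\frac{my^2}u\Big).$$
Here $e=e_\infty e_{\rm fin}$. The function $\phi_1$ is the indicator of a small open subgroup at the finite places, times a smooth cut-off $\phi_\infty$ equal to $1$ on a large fixed annulus.

With $m'=0$, the integral over $y_\infty$ in $\sK_q$ is
$$\int\phi_\infty(y)N(y)^{it}e_\infty(-\beta y)\,d^\times y,\qquad\beta=\Big(\frac m{cy'}\Big)_\infty,\quad N(\beta)\asymp T^2.$$
It has one stationary point, $y=t/(2\pi\beta)$. This point is non-degenerate, and $\phi_\infty=1$ near it. Substitute $y\mapsto y/\beta$. Changing the cut-off away from the stationary point has a negligible effect. So the integral equals $\kappa_tN(\beta)^{-it}$ up to a negligible error, with $\kappa_t$ independent of $\beta$. Stationary phase gives $|\kappa_t|\asymp T^{-1}$. The double integral is therefore a non-zero constant times $\kappa_tN(c/m)^{it}F(c/x)$, up to a negligible error.

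Now separate variables as in Section \ref{sec:typeI}. Keep $N(y)^{it}$ and $N(y')^{it}$, with smooth cut-offs, as the functions $\phi,\phi'$ of Lemma \ref{le:sep}. For $|\alpha_m|\le1$ we obtain, up to a negligible error,
\begin{equation}\label{eq:pair}
\sum_m\alpha_m\sum_{c\in qR}\frac{G_n(m,c)}{|c|}N(c)^{it}F\Big(\frac cx\Big)=T\int\langle\sP_qf_\xi,\sP_qf'_\xi\rangle\,d\nu(\xi).
\end{equation}
Here $\nu$ has total variation $O(1)$. The function $f_\xi$ has scale $(1,\delta)$, and its coefficients are $\alpha_m$ times a unitary character of $m$.

The measure $\nu$ is the Fourier transform of a smooth function, so we may discard the range $N(\xi_2y_0)>T$. In the remaining range, integrate by parts in $\sK_q(f'_\xi,f'_\xi)$ along the curves $(y_\infty,y'_\infty)\mapsto(ry_\infty,y'_\infty/r)$ with $r>0$. The factor $h(cyy')$ is constant on these curves, while $N(y/y')^{it}$ oscillates. So $\sK_q(f'_\xi,f'_\xi)$ is negligible, and $\|\sP_qf'_\xi\|\ll1$.

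For \eqref{eq:h3} take $n=3$, $q=1$, $M=A$ and $x=\ul B$. By Lemma \ref{le:inner}(iii), the right side of \eqref{eq:pair} is $O(TA^{1/2}(1+A/T^2)^{1/2})$. Choose the $\alpha_m$ to produce absolute values, and use Remark \ref{rem:sup}.

For \eqref{eq:h6} take $n=6$, $P=(QT)^{1/(3J+2)}$ and $M=P^{6J}$. We may assume that $Q\ll|x|$. Again $P^{3/2}|\delta|^{1/2}\le Q$. By Proposition \ref{prop:sieve}, the left side of \eqref{eq:amp}, with the twist $N(c)^{it}$ inserted, is
$$\ll TQP^{-J/2+\eps}\ll(QT)^{5/6+\eps}.$$
The amplifier is removed exactly as before, with $\mathscr B(Q,x)=(QT)^{5/6+\eps}|x|^\eps$ and $X_0=T^{C_0}$. The twist only multiplies $\lambda(r,d)$ by $N(r)^{6it}$, and $P$ is now large for every $Q\ge1$. Lemma \ref{le:mobius} and Remark \ref{rem:sup} finish the proof.
\end{proof}

\subsection{The unconditional estimate}
Fix $\eta>0$, small in terms of $\eps$. Let $U$ be smooth and even, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Put
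$$\Phi_T(y)=\frac1{2\pi}\int_{-\infty}^{-T\log y}\int_{\mathbb R}U(t)\exp(itv)\,dt\,dv=\mathbf 1_{y\le1}+O_C\big((1+T|\log y|)^{-C}\big).$$
Let $W_0$ be smooth, equal to $1$ on $[0,2]$ and zero beyond $3$. Replacing the sharp cut-off by $(W_0\Phi_T)(N(c)/X)$ with $T\asymp X^{3/16}$ costs $O(X^{13/16+\eps})$.

For $T=X^\eta$, Theorem \ref{thm:field} and a dyadic partition evaluate the smoothed sum with error $O(X^{4/5})$. The main term is $\frac65c_*X^{5/6}+O(1)$, because the Fourier transform of $\Phi_T(y)-\mathbf 1_{y\le1}$ in $\log y$ vanishes on $[-T,T]$. It remains to treat the differences
$$\Phi_{2T}(y)-\Phi_T(y)=\frac1T\int V_1\Big(\frac tT\Big)y^{-it}dt,\qquad X^\eta\le T\ll X^{3/16},$$
where $V_1$ is smooth and supported in $1\le|t|\le4$. These are negligible away from $y=1$. So we may replace $W_0$ by a function $W$ of compact support in $(0,\infty)$ that equals $1$ near $1$.

Write $\Lambda=\mu*\log$ and partition dyadically. For $AB\asymp X$ we must show that
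\begin{multline*}
\mathscr I=\frac1T\int V_1\Big(\frac tT\Big)\sum_{a,b}\mu(a)\log N(b)\,g(ab)\\
\times V\Big(\frac{N(a)}A\Big)V\Big(\frac{N(b)}B\Big)W\Big(\frac{N(ab)}X\Big)\Big(\frac X{N(ab)}\Big)^{it}dt\ll X^{13/16+\eps}.
\end{multline*}

\subsubsection*{Case 1: $BT\le X^{3/8+\eta}$}
Put $c=ab$. On the support, $\mu(a)=\mu(b)\mu(c)$. The bound follows from \eqref{eq:h6} with $q=b$.

\subsubsection*{Case 2: $B>X^{3/8}$}
By \eqref{eq:Ea}, the series $E_a$ arises from $D_1$ by inserting the factor $\prod_{p\mid a}(z_p+(1-z_p)\mathbf 1_{p\mid c})$. Inverting this gives
$$D_a(s)=\sum_{d\mid a}\ \sum_{d'\mid a^\infty}\mu(d)z_{dd'}E_{a/d}(s).$$
Use this identity of Dirichlet series in the sum over $b$. Then apply \eqref{eq:h3} for fixed $d,d'$, with lengths $A/|d|$ and $B/|d^2d'^3|$. As $A\ll X^{5/8}$, we get
$$\mathscr I\ll\log X\sum_{|dd'|\ll X}|dd'|^{-1}X^{1/2}(A+T^2)^{1/2}\ll X^{13/16+\eps}.$$

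\subsubsection*{Case 3: $X^{3/8+\eta}/T<B\le X^{3/8}$}
Put $Z=X^{3/8}/B$, so that $1\le Z\le TX^{-\eta}$. As in \cite{OAI1}, we localise both variables. Split the range of $\log N(a)$ into $O(Z)$ intervals of length $1/Z$. For $a$ in the $j$-th interval, the $t$-integral confines $\log N(b)$ to an interval of length $O(1/Z)$, up to a negligible error. So we may drop $W$, and replace $\log N(b)V(N(b)/B)$ by $w_j(b)\log X$. Here $w_j$ is bounded, supported on such an interval, and smooth at scale $1/Z$.

Cauchy--Schwarz gives $|\mathscr I|^2\ll X^\eps A\mathscr M$, where
$$\mathscr M=\sum_j\frac1T\int V_2\Big(\frac tT\Big)\sum_{\substack{a\in\mathbb Z[\omega]\\a\equiv1\,(3)}}W_j\Big(\frac{N(a)}A\Big)\Big|\sum_bg(b)\ol{\Big(\frac ab\Big)_3}w_j(b)N(b)^{-it}\Big|^2dt.$$
Here $W_j$ is a smooth majorant of the $j$-th interval at scale $1/Z$, and $V_2\ge|V_1|$ is smooth and supported in $|t|\asymp1$. Since $A/Z\asymp X^{5/8}$, it suffices to prove that $\mathscr M\ll X^{1+\eps}/Z$.

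Open the square and put $d=(b_1,b_2)$. By Poisson summation \cite[Corollary 4.1]{DR}, the sum over $a$, multiplied by $g(b_1)\ol{g(b_2)}$, equals
$$\frac{4\pi A\,\mu^2(b_1)\mu^2(b_2)}{9\sqrt3\,N(b_1b_2)^{1/2}}\sum_{h\in\mathbb Z[\omega]}\tilde c_d(h)\Big(\frac{dh}{b_1/d}\Big)_3\ol{\Big(\frac{dh}{b_2/d}\Big)_3}\,\ddot W_j\bigg(\sqrt{\frac{N(dh)A}{N(b_1b_2)}}\bigg).$$
Here $|\tilde c_d(h)|\le N((d,h))$, and $\ddot W_j$ is a Hankel transform of $W_j$. It satisfies $u^i\ddot W_j^{(i)}(u)\ll_{i,C} Z^{i-1}(1+u/Z)^{-C}$.

The frequency $h=0$ forces $b_1=b_2$ and contributes $O(X/Z)$. The other frequencies may be restricted to $N(dh)\le X^{\eta}H$, where
$$H=B^2Z^2/A\asymp BX^{-1/4}.$$
In this range $\sum_{h\ne0}|\tilde c_d(h)|\ll X^\eps H/N(d)$.

Suppose that $T\ge H$. The $t$-integral forces $N(b_1)=N(b_2)(1+O(X^\eta/T))$. There are $O(X^\eps(B+B^2/T))$ such pairs, and each occurs for $O(1)$ values of $j$. The non-zero frequencies therefore contribute
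$$\ll X^\eps\frac{AH}{BZ}\Big(B+\frac{B^2}T\Big)\ll\frac{X^{1+\eps}}Z.$$

Suppose that $T<H$. Remove the condition $(b_1/d,b_2/d)=1$ by a M\"obius sum over $d'$. Separate the smooth factors by Fourier inversion in $\log N(b_1)$ and $\log N(b_2)$. Frequencies larger than $ZX^{\eta/2}=o(T)$ are negligible. We are left with products of two smooth sums, of length $B/N(dd')$, of
$$\mu^2(b)\mathbf 1_{(b,dd')=1}\Big(\frac{dh}b\Big)_3^{\pm1}N(b)^{it'},\qquad|t'|\asymp T.$$
The convexity bound for Hecke $L$-functions on $\Re s=\frac12+\eps$ shows that each sum is $\ll X^\eps(B/N(dd'))^{1/2}(HT^2)^{1/4}$. A pole, if present, contributes negligibly because $|t'|\asymp T$. Summing over $j,d,d',h$ gives
$$\ll X^\eps Z\cdot\frac A{BZ}\cdot H\cdot BH^{1/2}T\ll X^\eps AH^{5/2}\asymp\frac{X^{1+\eps}}Z\cdot\frac{B^{1/2}}{X^{1/4}}\ll\frac{X^{1+\eps}}Z.$$
This completes Case 3, and proves that $\mathscr S(X)\ll X^{13/16+\eps}$.

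\subsection{The conditional estimate}
Assume GRH. In the definition of $\Xi$ we now take
$$\Pi(w)=\frac{(w-\frac16)(w-\frac12)}{w-\frac56}\big(1-3^{3w-5/2}\big)\big(1-4^{3w-5/2}\big).$$
This function is entire and has a simple zero at $\frac56$. For a primary prime $p$ we have $\Psi_p=\Psi$. By \eqref{eq:res}, $\Xi(p,\frac56)$ is a non-zero constant times $\ol{g(p)}|p|^{-1/6}$. Apply \eqref{eq:afe} with $s=\frac56$ and $Y=|p|^{1/2}$, and expand both series. This gives
\begin{equation}\label{eq:expand}
\ol{g(p)}=|p|^{-1/4}\sum_bg(p,b)\,U_{p,b}\big(|b|/|p|^{1/2}\big).
\end{equation}
Up to a constant factor,
\begin{align*}
U_{p,b}(z)={}&\int_{(2)}\Pi(w)\zeta_S(3w-\tfrac12)z^{-w}\,\frac{\exp((w-\frac56)^2)}{w-\frac56}\,dw\\
&-\int_{(-1)}\Pi(w)\gamma(w;p,b)\zeta_S(\tfrac52-3w)z^{w-1}\,\frac{\exp((w-\frac56)^2)}{w-\frac56}\,dw.
\end{align*}
This function depends on $p$ and $b$ only through their classes modulo $18$.

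The first integrand is entire. By Proposition \ref{prop:fe}(ii), the only pole of the second in $\Re w\le1$ is at $\frac56$. Moving contours, we find that $U_{p,b}(z)$ and $zU'_{p,b}(z)$ are $O_C(z^{-1/5}(1+z)^{-C})$. We also find that
$$U_{p,b}(z)=z^{-1/6}\mathcal Q_{p,b}(\log z)+O(1)\qquad(z\le1),$$
for certain polynomials $\mathcal Q_{p,b}$.

Multiply \eqref{eq:expand} by $\log|p|$ and sum over $|p|\le X$. The terms with $p^2\mid b$ contribute $O(1)$. In all other terms $g(p,b)=g(b)\ol{(p/b)_3}$, so $b$ is squarefree.

If $b\ne1$, the symbol $(p/b)_3$ stays non-principal after twisting by characters modulo $18$. Under GRH, its sum against $\log|p|$ over the primes $|p|\le X'$ in a fixed class is $O(X'^{1/2}\log^2(2X'|b|))$. By partial summation, a range $|p|\asymp X'$ contributes
$$\ll X'^{1/4+\eps}\sum_b\Big(\frac{|b|}{X'^{1/2}}\Big)^{-1/5}\Big(1+\frac{|b|}{X'^{1/2}}\Big)^{-2}\ll X'^{3/4+\eps}.$$

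The term $b=1$ equals $|p|^{-1/6}\mathcal Q_{p,1}(-\frac12\log|p|)+O(|p|^{-1/4})$. Under GRH its total is $X^{5/6}\mathcal Q(\log X)+O(X^{3/4})$, for some polynomial $\mathcal Q$. The unconditional estimate forces $\mathcal Q=\frac65c_*$. Hence $\mathscr S(X)\ll X^{3/4+\eps}$. \qed

\end{document}
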